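\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\G{{\mathcal G}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\Re{{\rm Re\,}}

\begin{document}

\title{Prime and composite entire functions of bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 30D05; Secondary 30D20, 14H30}
\keywords{Ritt's theorems, decompositions of entire functions, Eremenko--Lyubich class}

\begin{abstract}
We extend both decomposition theorems of Ritt from polynomials to the semigroup of entire functions with a bounded set of singular values, with no restriction on growth. We list all solutions of $f\circ p=g\circ q$ in which $p,q$ belong to this semigroup and $f,g$ are arbitrary entire functions. The same list describes all entire solutions in which one of $f,g$ is a polynomial, and it includes two sporadic families with no algebraic counterpart. We deduce that two decompositions of a function into prime factors from the semigroup have the same length and are connected by explicit elementary moves.
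\end{abstract}

\maketitle

\section{Introduction}

A non-linear entire function $F$ is called {\it prime} if, whenever $F=f\circ p$ with $f,p$ entire, one of $f,p$ is linear. Two decompositions of $F$ are called {\it equivalent} if one is obtained from the other by replacing neighbouring factors $f,p$ with $f\circ\mu^{-1},\mu\circ p$, where $\mu$ is linear. The basic problems of decomposition theory are to compare the decompositions of a given function into primes, and to solve the equation
\begin{equation}\label{main}
f\circ p=g\circ q .
\end{equation}

For polynomials both problems were settled by Ritt \cite{Ri}. His first theorem says that any two decompositions into primes are connected by moves, each of which replaces one side of an identity \eqref{main} by the other. His second theorem says that these identities come from powers and from the Chebyshev polynomials $T_n$. Pakovich \cite{P1} carried both theorems over to Laurent polynomials (see also \cite{Z}). In that setting the second theorem contains the classification of Bilu and Tichy \cite{BT}.

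One motivation of \cite{P1} was equation \eqref{main} for entire functions. In \cite{P2} Pakovich found all its entire solutions with polynomial $f$ and $g$, and remarked that no analogue of Ritt's results was known for entire functions. The opposite case, where $p$ and $q$ are polynomials, was raised by Flatto \cite{Fl} and solved by Lysenko \cite{Ly}. Other special cases are treated in \cite{RR}, \cite{FS}, \cite{NY}. In all these results some of the four functions are polynomials by assumption. For general entire functions, Eremenko and Rubel \cite{ER} proved that greatest common right factors exist.

In this paper we construct the decomposition theory for a semigroup of transcendental functions. Say that a holomorphic function is {\it of bounded type} if it is an unramified covering over $\{|z|>\rho\}$ for some $\rho$. For an entire function this means that its critical and finite asymptotic values form a bounded set. Denote by $\B$ the set of non-constant entire functions of bounded type, that is, the Eremenko--Lyubich class \cite{EL} together with the polynomials. The set $\B$ is closed under composition. It contains $L(e^z)$ for every non-constant Laurent polynomial $L$, all entire functions with finitely many singular values, and functions of arbitrarily fast growth. By a {\it maximal decomposition} we mean a decomposition into prime functions belonging to $\B$. Such a decomposition need not exist, as the example of $e^z$ shows.

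The paper is organized as follows. In Section \ref{s2} we study the component of the analytic curve $f(x)=g(y)$ that is parametrized by $p,q$. The main result (Theorem \ref{fin}) is that for $p,q\in\B$ this component has finite degree over one of the axes. For polynomials the corresponding rigidity comes from the cyclic monodromy at infinity. Here it comes from a harmonic measure estimate: otherwise each of $f,g$ would grow much faster than the other.

Theorem \ref{fin} reduces \eqref{main} to a question about algebraic components of the curve $g(y)=g(y')$, which we describe in Section \ref{s3}. In Section \ref{s4} we solve \eqref{main} when these components come from a polynomial right factor of $g$, and in Section \ref{s5} we treat the remaining case. In Section \ref{s6} we collect the results and prove the analogue of the first Ritt theorem.

For an integer $m$ and an entire function $R$, define an entire function $T_{m,R}$ by
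$$T_{m,R}(\cos z)=\cos\big(mz+\sin z\,R(\cos z)\big),$$
so that $T_{m,0}=T_{|m|}$. Our results are summarized in the following statement.

\begin{theorem}\label{1.1}
Let $f,g,p,q$ be non-constant entire functions satisfying \eqref{main}. Assume that $p,q\in\B$, or that one of $f,g$ is a polynomial. Then there are entire functions $h,w,\tilde f,\tilde g,\tilde p,\tilde q$ such that
$$f=h\circ\tilde f,\quad g=h\circ\tilde g,\quad p=\tilde p\circ w,\quad q=\tilde q\circ w,\quad \tilde f\circ\tilde p=\tilde g\circ\tilde q .$$
Up to interchanging its two sides and replacing each by an equivalent decomposition, the last identity is one of the following. Here $R$ is entire, $n,l\ge1$, $r\geq 0$ and $k,m$ are integers, and $\gcd(n,r)=\gcd(n,m)=1$.
\begin{itemize}
\item[1)] $z^rR^n(z)\circ z^n=z^n\circ z^rR(z^n)$.
\smallskip
\item[2)] $(1-z^2)R^2(z)\circ\cos z=z^2\circ \sin z\,R(\cos z)$.
\smallskip
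\item[3)] $T_{m,nR}\circ T_n=T_n\circ Q$, where $Q(\cos z)=\cos\big(mz+\sin nz\,R(\cos nz)\big)$.
\smallskip
\item[4)] $(-1)^kT_{lm,\,nlR}\circ\cos nz=T_{nl}\circ\cos\big(mz+\frac{k\pi}{nl}+\sin nz\,R(\cos nz)\big)$.
\smallskip
\item[5)] $(-1)^k\cos\big(l\sqrt z\,R(z)\big)\circ z^2=T_l\circ\cos\big(\frac{k\pi}{l}+zR(z^2)\big)$.
\smallskip
\item[6)] $\tilde f\circ\tilde p=T_n\circ\tilde q$, where $n$ is $3$ or $4$, the curve $\tilde f(x)=T_n(y)$ is irreducible, and $\tilde f^2-1$ has exactly three zeros of odd multiplicity. If $n=4$, exactly one of them is a zero of $\tilde f+1$. The normalization of the curve is then $\C^*$, and $\tilde p,\tilde q$ are its coordinate functions composed with $e^{iz}$.
\smallskip
\item[7)] $(z^2-1)^3\circ\sqrt{2/3}\,(s+1)\sin z=(3z^4-4z^3)\circ\frac{s^3+4}{3}$, where $s=1+i\sqrt2\cos z$.
\smallskip
\item[8)] $\big(-\cos\sqrt{f_0}\,\big)\circ p_0=\cos\sqrt z\circ(\pi+q_0)^2$, where $f_0\circ p_0=z^2\circ q_0$ is an identity of type 1) with $n=2$, or of type 2).
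\end{itemize}
Furthermore, any two maximal decompositions of an entire function have the same length. Up to equivalence, one is obtained from the other by a chain of moves, each of which exchanges the two sides of an identity of type 1), of type 3), or of type 6) with $n=3$, composed with linear functions.
\end{theorem}

In particular, a maximal decomposition whose factors are transcendental and non-periodic is unique up to equivalence.

Type 6) has no algebraic counterpart, because for a polynomial $\tilde f$ the number of zeros of $\tilde f^2-1$ of odd multiplicity is even. Examples with all four functions in $\B$ are given at the end of Section \ref{s4}.

We do not solve \eqref{main} for arbitrary entire $p$ and $q$. Without our assumptions the list would have to be longer, as the identity $ze^z\circ e^z=e^z\circ(z+e^z)$ shows.

\section{\label{s2}The equation $f\circ p=g\circ q$ for functions of bounded type}

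\subsection{Preliminaries}
All maps between Riemann surfaces are assumed to be holomorphic and non-constant. An {\it affine curve} is a compact connected Riemann surface with a non-empty finite set of {\it punctures} removed. A map of affine curves is {\it rational} if it extends to the compactifications, and {\it finite} if it is proper. We write $A_\rho=\{|z|>\rho\}$ and $M(r,f)=\max_{|z|=r}|f(z)|$.

\begin{lemma}\label{pic}
Let $w:C\to Z$ be a map from an affine curve to a non-compact Riemann surface. Then $Z$ is an affine curve and $w$ omits finitely many points. If $w$ is not rational, or if $C$ is $\C$ or $\C^*$, then $Z$ is $\C$ or $\C^*$.
\end{lemma}

\begin{proof}
If $Z$ is not hyperbolic, it is $\C$ or $\C^*$, and the classical Picard theorem applies. If $Z$ is hyperbolic, then $C\ne\C,\C^*$ by the Liouville theorem. By the Picard theorem for Riemann surfaces \cite{Ro}, $w$ extends to each puncture after at most one point is added to $Z$. The extension is defined on a compact surface, so it is surjective.
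\end{proof}

\begin{lemma}\label{bt}
In the setting of Lemma \ref{pic}, let $x:Z\to\C$ be a function. If $x\circ w$ is of bounded type, then so is $x$. In particular, left factors of functions from $\B$ lie in $\B$.
\end{lemma}

\begin{proof}
Choose $\rho$ such that $x\circ w$ is a covering over $A_\rho$ and $x^{-1}(A_\rho)\subset w(C)$. Let $D\subset A_\rho$ be a disc. Composing $w$ with the branches of $(x\circ w)^{-1}$ on $D$, we obtain a section of $x$ over $D$ through every point of $x^{-1}(D)$. Two sections that meet coincide, so $D$ is evenly covered.
\end{proof}

Now let $f,g$ be entire, and let $p,q$ be functions on an affine curve $C$ satisfying \eqref{main}. The image of $(p,q)$ lies in one irreducible component of the analytic curve $f(x)=g(y)$. As in \cite{ER}, we pass to the normalization $\Gamma$ of this component, and we denote the coordinate functions on $\Gamma$ by $x,y$. Then
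\begin{equation}\label{norm}
p=x\circ w,\qquad q=y\circ w,\qquad f\circ x=g\circ y
\end{equation}
for some $w:C\to\Gamma$. The map $(x,y):\Gamma\to\C^2$ is proper, and it is injective outside a discrete set. By Lemma \ref{pic}, $\Gamma$ is an affine curve, and it is $\C$ or $\C^*$ when $C=\C$.

We will use the following known case of Theorem \ref{1.1}. It is Theorem A of \cite{P2}, which is deduced there from Theorems 7.2 and 8.1 of \cite{P1}. In case 7) we have chosen another uniformization of the same curve.

\begin{theorem}[Pakovich]\label{pol}
If $f,g$ are polynomials and $p,q$ are entire, then the conclusion of the first part of Theorem \ref{1.1} holds with polynomials $h,\tilde f,\tilde g$. The identity is of type 1) or 2) with $R$ a polynomial, of type 3) or 4) with $R=0$, or of type 7).
\end{theorem}

\subsection{The finiteness theorem}
The proof uses two classical estimates. The first is Schottky's theorem, which we apply in the spirit of P\'olya's work \cite{Po} on the growth of composite functions. The second is Beurling's estimate (see \cite{Ah}, Chapter 3). Let $u$ be subharmonic in $|\eta-\eta_0|<D$ with $u\le L$, where $L>0$, and let $u\leq 0$ on a path from $\eta_0$ to the boundary. Then
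\begin{equation}\label{beu}
u(\eta)\le\frac{4L}{\pi}\sqrt{|\eta-\eta_0|/D}.
\end{equation}

\begin{theorem}\label{fin}
Suppose that the functions $p,q$ in \eqref{norm} are of bounded type. Then at least one of $x,y$ is rational on $\Gamma$. If $f=g$, then both are rational.
\end{theorem}

\begin{proof}
By Lemma \ref{bt}, $x$ and $y$ are coverings over some $A_{\rho_0}$. For large $\sigma$ define an increasing unbounded function $a(\sigma)$ by
$$M(e^{a(\sigma)},f)=M(e^\sigma,g).$$
We will show that if $x$ is not rational, then $a(\sigma)/\sigma\to\infty$. This proves the theorem: interchanging $x$ and $y$ replaces $a$ by its inverse, and $a(\sigma)=\sigma$ when $f=g$.

A component of $x^{-1}(A_{\rho_0})$ on which $x$ has finite degree is a punctured disc, with $x\to\infty$ at the centre. It is therefore a punctured neighbourhood of a puncture of $\Gamma$. If all components were of this kind, $x$ would take each large value finitely many times and would be rational. Hence some component is a universal covering of $A_{\rho_0}$.

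Fix $\rho_1>\rho_0$ and lift the path $\rho_1e^{it}$, $t\ge0$, to this component. The lift $c(t)$ runs along a non-compact component of the closed one-dimensional submanifold $\{|x|=\rho_1\}$, so it leaves every compact subset of $\Gamma$. Since $(x,y)$ is proper, $y(c(t))\to\infty$. Discarding an initial piece of $c$, we may assume that $c$ lies in $y^{-1}(A_{\rho_0})$.

As $y$ is a covering over $A_{\rho_0}$, there are a map $\lambda:\{\Re\eta>\log\rho_0\}\to\Gamma$ and a path $\tilde c$ in this half-plane such that $y(\lambda(\eta))=e^\eta$ and $\lambda\circ\tilde c=c$. Set $\psi=x\circ\lambda$. Then
$$f(\psi(\eta))=g(e^\eta),\qquad |\psi|=\rho_1\ \text{ on }\tilde c,\qquad \Re\tilde c(t)\to+\infty .$$

Let $\sigma$ be large. Choose $\eta_0\in\tilde c$ with $\Re\eta_0=\sigma$, and put $\rho=e^{a(\sigma+200)}$. In the disc $|\eta-\eta_0|<200$ we have $|f(\psi)|\le M(\rho,f)$. So in this disc $\psi$ omits points $v_1,v_2$ at which $|f|$ attains its maximum on the circles of radii $2\rho$ and $4\rho$. The function $(\psi-v_1)/(v_2-v_1)$ omits $0$ and $1$, and its modulus at $\eta_0$ is at most $3/2$. By Schottky's theorem,
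$$\log|\psi(\eta)|\le a(\sigma+200)+O(1)\qquad\text{for }|\eta-\eta_0|<100 .$$

On the other hand, there is $\eta_1$ with $\Re\eta_1=\sigma$ and $|\eta_1-\eta_0|\le\pi$ such that $|g(e^{\eta_1})|=M(e^\sigma,g)$. By the maximum principle for $f$, we have $\log|\psi(\eta_1)|\ge a(\sigma)$. Apply \eqref{beu} to $u=\log(|\psi|/\rho_1)$ with $D=100$. Since $4/\sqrt{100\pi}<1/4$, we obtain
$$a(\sigma)\le\tfrac14\,a(\sigma+200)+O(1).$$
Thus $a(\sigma+200)\ge2a(\sigma)$ for all large $\sigma$, and $a(\sigma)/\sigma\to\infty$.
\end{proof}

\section{\label{s3}Algebraic components of the curve $g(y)=g(y')$}

Following Lysenko \cite{Ly}, we start with groups of germs at infinity. The limit argument in the next proof is familiar from the theory of such groups (see \cite{Na}). We also use the theorem of P\'erez-Marco \cite{PM}: if the multiplier of a holomorphic germ has modulus one and is not a root of unity, then no orbit other than the fixed point converges to the fixed point.

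\begin{lemma}\label{germ}
Let $g$ be an entire function, and let $\G$ be a finitely generated group of germs $\gamma(t)=\lambda t+c_0+c_1/t+\dots$ at infinity such that $g\circ\gamma=g$. Then $\G$ is finite or has an infinite cyclic subgroup of finite index.
\end{lemma}

\begin{proof}
If $|\lambda|\neq1$, then iterates of $\gamma$ or $\gamma^{-1}$ bring every point near infinity into a fixed compact set, and $g$ is bounded. So $|\lambda|=1$.

Suppose that $\lambda$ is not a root of unity. For large $\rho$, the set $\{|g|>M(\rho,g)\}$ lies in $A_\rho$ and is mapped by $\gamma$ into itself. Let $\Omega$ be one of its components. It is unbounded, so no iterate of $\gamma$ is the identity on $\Omega$, and therefore $\Omega$ contains a non-periodic point. The orbit of this point is an infinite subset of a fibre of $g$, so it converges to infinity. This contradicts the theorem of P\'erez-Marco.

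Thus all multipliers are roots of unity. As $\G$ is finitely generated, the subgroup $\G_1$ of germs with $\lambda=1$ has finite index. Assume that $\G_1$ is non-trivial, and choose $\tau(t)=t(1+ct^{-m}+\dots)\in\G_1$, $c\ne0$, with $m\geq 1$ minimal. In the coordinate $\zeta=t^m/(mc)$ on an attracting petal of $\tau$, every $\delta\in\G_1$ has the form $\zeta+b(\delta)+o(1)$. Here $b:\G_1\to\C$ is a homomorphism and $b(\tau)=1$.

Let $\Phi$ be the Fatou coordinate of $\tau$, so that $\Phi\circ\tau=\Phi+1$ and $d\Phi/d\zeta\to1$ as $\Re\zeta\to+\infty$ (see \cite{Mi}, \S10). The function $k=g\circ\Phi^{-1}$ has period $1$, and so it extends to a non-constant entire function. For $\delta\in\G_1$ put
$$\delta_j(u)=\Phi\circ\delta\circ\Phi^{-1}(u+j)-j .$$
Then $k\circ\delta_j=k$, and $\delta_j(u)\to u+b(\delta)$ locally uniformly as $j\to\infty$. Hence $b(\delta)$ is a period of $k$. If $b(\delta)=0$, the local injectivity of $k$ at a non-critical point gives $\delta_j={\rm id}$ for large $j$, and so $\delta={\rm id}$. Therefore $\G_1$ embeds in the group of periods of $k$, which is cyclic.
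\end{proof}

\begin{proposition}\label{alg}
Let $g$ be entire, and let $\Sigma_1,\dots,\Sigma_k\subset\C^2$ be irreducible algebraic curves on which $g(y)=g(y')$. Then $g=g_1\circ P$, where $P$ is a polynomial and $g_1$ is entire, and one of the following holds:
\begin{itemize}
\item[a)] $P(y')-P(y)$ is constant on each $\Sigma_i$;
\item[b)] $g_1=h\circ\cos\sqrt z$ with $h$ entire, and $\cos\sqrt{P(y')}=\cos\sqrt{P(y)}$ on each $\Sigma_i$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that the collection of curves is closed under interchanging $y$ and $y'$. If $y'=o(y)$ on a branch of some $\Sigma_i$ at infinity, then every large $y$ has the same image under $g$ as a point of modulus at most $|y|/2$, and $g$ is bounded. The same applies with $y$ and $y'$ interchanged. So on every branch at infinity $y'/y$ has a finite non-zero limit, and each $\Sigma_i$ is finite over both axes.

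For a suitable $N$, all these branches have the form $y=t^N$, $y'=\gamma(t)^N$, with $\gamma$ an invertible germ at infinity. Let $\G$ be generated by these germs and the rotation of order $N$. Lemma \ref{germ} applies to $\G$ and the function $g(t^N)$.

\smallskip
\noindent{\it A graph.} Let $V=\{\gamma(t)^N:\gamma\in\G\}$, a set of convergent Laurent series containing $y=t^N$. Join $v$ and $v'$ by an edge if $(v,v')$ satisfies the equation of some $\Sigma_i$. For $v\in V$, all solutions $v'$ of these equations lie in $V$. The resulting graph is connected and locally finite. All its vertices are integral over $\C[v]$ for any vertex $v$, and they satisfy $g(v)=g(y)$.

Let $K=\C(V)$, and let $A$ be the group of $\C$-automorphisms of $K$ that preserve $V$. It acts by automorphisms of the graph. It contains the substitutions from $\G$, which act transitively on $V$ with finite stabilizers. A $\C$-embedding of $K$ into its algebraic closure that sends $y$ to a vertex maps $V$ onto $V$, and so belongs to $A$. In particular, $K/\C(y)$ is a Galois extension whose group lies in $A$.

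Suppose that $B\ni y$ is a finite block for the action of $A$ on $V$. The product of its elements is Galois invariant and integral over $\C[y]$. It is therefore a polynomial $P(y)$, and its degree is $|B|$. An element of $A$ that takes $y$ into $B$ preserves $B$, so $P(v)=P(y)$ for $v\in B$. Hence $B$ is the set of all roots of $P(T)=P(y)$, and $g=g_1\circ P$ with $g_1$ entire. If $\G$ is finite, we take $B=V$ and obtain a).

\smallskip
\noindent{\it The infinite case.} Let $\tau$ generate an infinite cyclic subgroup of finite index in $\G$. It acts freely on $V$, with finitely many orbits represented by $v_1,\dots,v_e$. Put $V^+=\{\tau^jv_i: j\ge0,\ 1\le i\le e\}$. An edge changes the exponent $j$ by a bounded amount, and the distance between $\tau^jv_i$ and $\tau^{j+1}v_{i'}$ is bounded. So $V^+$ has finite edge boundary. Moreover, any infinite set with infinite complement and finite edge boundary differs from $V^+$, or from its complement, by a finite set.

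Let $A^+$ consist of those $\sigma\in A$ for which $\sigma V^+$ differs from $V^+$ by a finite set. It has index at most two in $A$. As is usual for graphs with two ends, define
$$\chi(\sigma)=|V^+\setminus\sigma V^+|-|\sigma V^+\setminus V^+|,\qquad\sigma\in A^+ .$$
This is a homomorphism to $\Z$ with $\chi(\tau)=e\neq 0$, and conjugation by an element of $A\setminus A^+$ changes its sign.

If a subgroup of $A^+$ has a finite orbit, then the edge boundaries of the corresponding sets $\sigma V^+$ lie in one finite ball. So $\chi$ is bounded on this subgroup and hence vanishes on it. It follows that an orbit of $A_0=\ker\chi$ meets each orbit of $\tau$ at most once. Thus $A_0$ is a normal subgroup of $A$ with finite orbits, and $B=A_0y$ is a finite block.

Let $P$ and $g_1$ correspond to this block, and put $s=P(y)$. The field $L=\C(\sigma s:\sigma\in A)$ is fixed pointwise by $A_0$. The extension $K/\C(s)$ is Galois, its group is the stabilizer of $B$, and $A_0$ has index at most two in this stabilizer. Therefore $[L:\C(s)]\le2$.

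The integral closure of $\C[s]$ in $L$ is $A$-invariant, so $A$ acts on the corresponding affine curve $Z$. The element $\tau$ acts with infinite order, since no non-trivial power of it preserves $B$. Hence $Z$ is $\C$ or $\C^*$. The non-constant function $g_1(s)$ on $Z$ is $A$-invariant. This excludes $\C^*$, and it forces $\tau$ to act on $Z=\C$ as a translation. So in a suitable coordinate $u$ on $Z$, the group $A$ acts as $\{u+2\pi j\}$ or as $\{\pm u+2\pi j\}$, $j\in\Z$.

In the first case $L=\C(s)$, so $u$ is linear in $s$, and a) holds. In the second case $g_1(s)=h(\cos u)$ with $h$ entire. If $L=\C(s)$, then $u$ is linear in $s$. Otherwise we may assume that the involution of $L/\C(s)$ is $u\mapsto-u$, and then $u^2$ is linear in $s$. Either way $u^2$ is a polynomial in $y$, and b) holds with this polynomial in place of $P$.
\end{proof}

\section{\label{s4}Solutions coming from a polynomial right factor of $g$}

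In this section and the next, $f,g,p,q$ is an entire solution of \eqref{main}, so that the curve $\Gamma$ in \eqref{norm} is $\C$ or $\C^*$. We assume that $x:\Gamma\to\C$ is finite of degree $d\ge2$.

Let $\tilde\Gamma\to\C$ be the Galois closure of $x$, with group $G$, and write $\Gamma=\tilde\Gamma/H$. The subgroup $H$ contains no non-trivial normal subgroup of $G$. Since $\C$ is simply connected, $G$ is generated by elements that have fixed points on $\tilde\Gamma$. Let $y_1=y,y_2,\dots,y_d$ be the conjugates of $y$, regarded as functions on $\tilde\Gamma$. They are distinct, and $g(y_i)=f(x)$ for all $i$.

To establish the first part of Theorem \ref{1.1}, it is enough to write $g=h\circ\tilde g$ and to bring $x$ and $y$ to one of the listed forms, so that $\tilde f(x)=\tilde g(y)$. The equality $f=h\circ\tilde f$ then follows. Linear changes of $x$ and $y$ are allowed. When $\Gamma=\C^*$ we use the coordinate $e^{iz}$, through which $w$ lifts.

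\begin{lemma}\label{cyc}
Suppose that $H=1$, and that $y\circ\sigma=\omega(\sigma)y$ for a faithful character $\omega$ of $G$. Then $x,y$ are the inner functions of an identity of type 1) or 2).
\end{lemma}

\begin{proof}
The group $G$ is cyclic and $\Gamma/G=\C$. If $\Gamma=\C$, we may take $x=z^d$, and then $y=z^rR(z^d)$ with $\gcd(r,d)=1$. If $\Gamma=\C^*$, a generator of $G$ must interchange the punctures, so it is an involution. We may then take $x=\cos z$. The function $y$ is odd in $z$, so $y=\sin z\,R(\cos z)$.
\end{proof}

\begin{theorem}\label{pcase}
Suppose that $g=g_1\circ P$, where $P$ is a polynomial and $P(y_1)=\dots=P(y_d)$. Then the conclusion of the first part of Theorem \ref{1.1} holds, with an identity of one of the types 1)--7).
\end{theorem}

\begin{proof}
If $y$ is rational, then $P(y)$ is a polynomial in $x$, and Theorem \ref{pol} applies. Assume that $y$ is not rational.

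The map $(y_1,\dots,y_d)$ takes $\tilde\Gamma$ into one component of the algebraic curve $P(u_1)=\dots=P(u_d)$. Let $E$ be the normalization of this component, and $Y:\tilde\Gamma\to E$ the induced map. By Lemma \ref{pic}, $E$ is $\C$ or $\C^*$. The group $G$ acts faithfully on $E$ by permuting the coordinates, and $Y$ is equivariant. The stabilizer of the function $\theta=u_1$ is $H$, and $g\circ\theta$ is $G$-invariant.

Near infinity, every branch of $P(u')=P(u)$ is a single-valued function of $u$. Hence $\theta$ has a simple pole at each puncture of $E$.

\smallskip
\noindent{\it Case 1: $E=\C$.} Then $\theta$ is an isomorphism and $H=1$. After a linear change of $y$, the group $G$ acts on $y$ by rotations. So $g=h\circ z^d$, and Lemma \ref{cyc} gives 1) or 2).

\smallskip
\noindent{\it Case 2: $E=\C^*$.} We may assume that $\theta=\frac12(u+1/u)$, so that $y=\frac12(Y+1/Y)$. A non-trivial element of $G$ with a fixed point on $\tilde\Gamma$ has a fixed point on $E$. It therefore acts on $E$ as a reflection $u\mapsto\varepsilon^2/u$. So $G$ is dihedral of order $2n$, with $n\ge1$.

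Together with $u\mapsto1/u$, the group $G$ generates a group that preserves $g\circ\theta$. This group is finite, hence dihedral of some order $2nl$. Thus $g=h\circ T_{nl}$ and $T_{nl}(y)=\tilde f(x)$ for entire $h,\tilde f$, and $\varepsilon^{2nl}=1$ for every reflection in $G$. The group $H$ is trivial if $l>1$. If $l=1$, it is generated by $u\mapsto1/u$.

Let $b$ be the number of branch points of $\tilde\Gamma\to\C$. The Euler characteristic of $\tilde\Gamma$ equals $n(2-b)$.

If $b=1$, then $n=1$, $H=1$, and we may take $x=z^2$. We have $Y(-z)=\varepsilon^2/Y(z)$. After a possible change of the sign of $\varepsilon$, this gives $Y=\varepsilon e^{i\phi}$ with $\phi$ odd and entire. This is 5).

If $b=2$, then $\tilde\Gamma=\C^*$. The elements with fixed points on $\tilde\Gamma$ are reflections for the actions on both $\tilde\Gamma$ and $E$, so the two actions have the same subgroup of rotations. Choose the coordinate $e^{iz}$ so that $G$ is generated by $z\mapsto-z$ and $z\mapsto z+2\pi/n$, with $z\mapsto-z$ generating $H$ if $H\ne1$. We may then take $x=\cos nz$, and
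$$Y(-z)=\varepsilon^2/Y(z),\qquad Y(z+2\pi/n)=\omega Y(z),$$
where $\omega$ is a primitive $n$th root of unity. Write $Y=\varepsilon e^{i(mz+\phi(z))}$ with $\phi$ of period $2\pi$. The difference $\phi(z+2\pi/n)-\phi(z)$ is constant, and hence zero. So $\gcd(n,m)=1$. After a possible change of the sign of $\varepsilon$, the function $\phi$ is odd, and therefore $\phi=\sin nz\,R(\cos nz)$. If $H=1$, this is 4). If $H\ne1$, then $\varepsilon=\pm1$ and $\cos z$ is a coordinate on $\Gamma$, and we obtain 3).

If $b\ge3$, then $\tilde\Gamma\neq\Gamma$. So $H\ne1$, $l=1$ and $d=n$, and $n\ge3$ because $H$ is not normal. Apply the Riemann--Hurwitz formula to $x$, recalling that the Euler characteristic of $\Gamma$ is non-negative.
\begin{itemize}
\item For odd $n$, a reflection acts on $G/H$ as a product of $(n-1)/2$ transpositions. So $b(n-1)/2\le n$, and $n=b=3$.
\item For even $n$, the two classes of reflections give $n/2$ and $n/2-1$ transpositions. Both classes occur, since neither generates $G$. So $n/2+(b-1)(n/2-1)\le n$. Hence $n=4$, $b=3$, and exactly one branch point gives two transpositions.
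\end{itemize}
In both cases $\Gamma=\C^*$. Since $d=n$, the curve $\tilde f(x)=T_n(y)$ is irreducible, and the branch points of $x$ are the zeros of $\tilde f^2-1$ of odd multiplicity. For $n=4$, two transpositions occur exactly at such zeros of $\tilde f+1$. This is 6).
\end{proof}

The same count shows that any $\tilde f$ with the properties in 6) gives a curve with normalization $\C^*$. Such functions exist. Take Weierstrass functions $\wp,\zeta$ with periods $2\omega_1,2\omega_2$. By the Legendre relation, there is a function $\phi(u)=\alpha u+\beta\zeta(u)$ with
$$\phi(u+2\omega_1)=\phi(u)+2\pi,\qquad\phi(u+2\omega_2)=\phi(u).$$
The equality $\tilde f(\wp(u))=-\cos\phi(u)$ defines an entire function $\tilde f$. The zeros of $\tilde f^2-1$ of odd multiplicity are $\wp(\omega_1)$, $\wp(\omega_2)$, $\wp(\omega_1+\omega_2)$, and the values of $\tilde f$ at them are $1,-1,1$. The shift $u\mapsto u+2\omega_1$ permutes the roots of $T_n(y)=\tilde f(x)$ cyclically, so this curve is irreducible for $n=3$ and $n=4$.

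Near $x=\infty$ the function $\phi^2$ is a univalent function of $x$, so $\tilde f\in\B$. The function $\tilde p$ is a Laurent polynomial in $e^{iz}$. Hence $T_n\circ\tilde q\in\B$, and so $\tilde q\in\B$.

\section{\label{s5}Solutions coming from the right factor $\cos\sqrt{P}$}

Call a finite map $t:Z\to\C$ {\it odd} if either $Z=\C$ and $t(-z)=-t(z)$, or $Z=\C^*$ and $t(1/z)=-t(z)$.

\begin{lemma}\label{odd}
Let $t_1,t_2$ be odd maps of degree greater than one, and let $c\ne0$. Then no component of the curve $t_1(u_1)=c+t_2(u_2)$ has normalization $\C$ or $\C^*$.
\end{lemma}

\begin{proof}
Suppose that there is such a component, and let $t=t_1(u_1)$ on its normalization. If $t_1$ is defined on $\C^*$, then the normalization is $\C^*$ and $u_1$ is a monomial. Hence $t(a/z)=-t(z)$ for some $a$, and the constant term of the Laurent polynomial $t$ is zero. If $t_2$ is also defined on $\C^*$, then in the same way this constant term equals $c$, a contradiction. If $t_2$ is a polynomial, then
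$$t_2(u_2(z))=-2c+t_2(-u_2(a/z)),$$
which is a relation of the same kind between two polynomials. By symmetry, we may therefore assume that $t_1,t_2$ are both polynomials. Their degrees are odd.

By Theorem \ref{pol}, $t_1=U\circ U_1$ and $c+t_2=U\circ U_2$, where $U_1,U_2$ are the outer functions of an identity of type 1), 3) or 4). Two left factors of the same degree of a polynomial differ by a linear change of variable (\cite{Ri}, or \cite{P1}, Corollary 4.5). Since $t_1$ and $t_2$ are odd, it follows that the set of critical values of $U$ is symmetric about both $0$ and $c$. This set is finite, so it is empty, and $U$ is linear.

For types 3) and 4), the polynomials $t_1$ and $c+t_2$ now have the same non-empty set of critical values. It is symmetric about both $0$ and $c$, which is impossible.

For type 1), we may assume by symmetry that $U_1$ is the power $z^n$, $n\ge3$, up to a linear change of variable. Then the only critical value of $t_1$ is $0$. The polynomial $c+t_2$, of degree $e$ say, has at most $1+(e-1)/n$ distinct zeros. So it has at least $\frac23(e-1)$ critical points over $0$, counted with multiplicity. It has as many over $2c$, and this is too many.
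\end{proof}

\begin{theorem}\label{acase}
Suppose that each pair $(y_1,y_i)$ lies on an algebraic curve. Then the conclusion of the first part of Theorem \ref{1.1} holds.
\end{theorem}

\begin{proof}
Apply Proposition \ref{alg} to these curves. If all $P(y_i)$ are equal, we use Theorem \ref{pcase}. This happens in case a), because $\sigma\mapsto P(y\circ\sigma)-P(y)$ is then a homomorphism from the finite group $G$ to $\C$.

So assume that b) holds and that the $P(y_i)$ are not all equal. Let $t$ be a germ of $\sqrt{P(y)}$, regarded as a function of $x$. It has finitely many branches, and each has the form $\pm t+2\pi k$ with $k\in\Z$. Its monodromy group is a finite subgroup of the infinite dihedral group. Hence the branches are exactly $t$ and $2c-t$, where $c=\pi k\neq0$. Since $-t$ is not a branch, $t$ is single-valued on $\Gamma$. Thus
\begin{equation}\label{two}
t^2=P(y),\qquad (t-c)^2=\psi(x),\qquad g(y)=h(\cos t),
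\end{equation}
where $\psi$ is an entire function that is not a square.

If $P$ is a square, then $t=P_1(y)$ for a polynomial $P_1$, and Theorem \ref{pcase} applies to the polynomial $(P_1-c)^2$. Assume that $P$ is not a square. The first two equations in \eqref{two} then define irreducible curves. Their normalizations $\Gamma_1,\Gamma_2$ are dominated by $\Gamma$, so each is $\C$ or $\C^*$. In a suitable coordinate, the function $t$ on $\Gamma_1$ is an odd map $t_1$ of degree $\deg P$.

If $y$ is rational, then $\psi$ is a polynomial, and $t-c$ on $\Gamma_2$ is an odd map of degree $\deg\psi$. By Lemma \ref{odd}, one of $P,\psi$ is linear. The substitution $t\mapsto c-t$ interchanges their roles in \eqref{two}, so we may assume that $P$ is linear.

If $y$ is not rational, the two branches $t$ and $2c-t$ give a non-rational map from $\tilde\Gamma$ to the curve $t_1(u_1)=2c+t_1(u_2)$. By Lemmas \ref{pic} and \ref{odd}, $P$ is again linear.

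Put $q_0=(t-c)/k$ and $f_0=\psi/k^2$. After a linear change of $y$, we have
$$y=(\pi+q_0)^2,\qquad g=h\circ T_{|k|}\circ\cos\sqrt z,\qquad q_0^2=f_0(x).$$
The pair $(x,q_0)$ is generically injective on $\Gamma$, so $d=2$. Lemma \ref{cyc}, applied to $x$ and $q_0$, now gives 8).
\end{proof}

\section{\label{s6}Proof of Theorem \ref{1.1}}

\subsection{The first part}
Let $\Gamma,x,y$ be as in \eqref{norm}. If $x$ or $y$ is an isomorphism, we have 1) with $n=1$. Assume that neither is.

If one of the outer functions, say $g$, is a polynomial, then $x$ is finite. Theorem \ref{pcase} applies with $P=g$.

Now let $p,q\in\B$. By Theorem \ref{fin}, we may assume that $x$ is rational. Suppose that $x$ is bounded near a puncture. Then $y$ has a pole there, because $(x,y)$ is proper, and so $g$ is bounded near infinity. This is impossible, so $x$ is finite.

The function $y$ is of bounded type by Lemma \ref{bt}. So are its conjugates $y_i$, since each is the composition of $y$ with a finite map. We have $g\circ y_1=g\circ y_i$ on the affine curve $\tilde\Gamma$. By the second statement of Theorem \ref{fin}, the pair $(y_1,y_i)$ lies on an algebraic curve. Theorem \ref{acase} completes the proof. \qed

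\subsection{The second part}
Below, $\mu$ denotes a linear function, and {\it quadratic} means a polynomial of degree two. We use the theorem of A.~and C.~R\'enyi \cite{RR} that a polynomial right factor of a periodic entire function has degree at most two.

\begin{lemma}\label{stuck}
A function of the form $h\circ\cos\sqrt z\circ\mu$, with $h$ entire, has no prime right factor in $\B$.
\end{lemma}

\begin{proof}
We may assume that $\mu=z$. Suppose that $f\circ p=h\circ\cos\sqrt z$ with $p\in\B$ prime. Write $p=x\circ w$ and $\cos\sqrt z=y\circ w$ as in \eqref{norm}.

If $\Gamma=\C^*$, then $w=e^{w_1}$, and $w_1$ is linear because $p$ is prime. This is impossible, since $\cos\sqrt z$ is not periodic. So $\Gamma=\C$, and one of $w,x$ is linear.

If $w$ is linear, then $p$ is a polynomial by Theorem \ref{fin}. The periodic function $h(\cos t)$ then has the polynomial right factor $p(t^2)$ of degree at least four, a contradiction.

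If $x$ is linear, then $\cos t$ is a function of $p(t^2)$. For uncountably many $t$ there is $t'\neq\pm t$ with $p(t'^2)=p(t^2)$, and necessarily $t'\in\pm t+2\pi\Z$. Hence the even function $p(t^2)$ has a period $2\pi k$ with $k\geq 1$. So $p$ has the right factor $\cos(\sqrt z/k)=T_2\circ\cos(\sqrt z/2k)$ and is not prime.
\end{proof}

\begin{lemma}\label{move}
Let $f\circ p=g\circ q$, where $p,q\in\B$ are prime and $q$ is not of the form $\mu\circ p$. Then one of the following holds.
\begin{itemize}
\item[a)] The function $p$ is quadratic and $f$ has a right factor $\cos\sqrt z\circ\mu$, or the same is true of $q$ and $g$.
\item[b)] The functions $p,q$ are not both quadratic, and $f=h\circ\tilde f$, $g=h\circ\tilde g$ with $\tilde f,\tilde g\in\B$ prime. The identity $\tilde f\circ p=\tilde g\circ q$ holds and is of type 1), of type 3), or of type 6) with $n=3$. Moreover, $\tilde f$ is quadratic only if $q$ is, and $\tilde g$ is quadratic only if $p$ is.
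\end{itemize}
\end{lemma}

\begin{proof}
The statement is symmetric in the two sides. Apply the first part of Theorem \ref{1.1}. If $w$ were non-linear, then $\tilde p$ and $\tilde q$ would both be linear, which is excluded. So $w$ is linear and $\tilde p,\tilde q$ are prime.

The cosine of an entire function is never prime, because $\cos z=T_2(\cos(z/2))$. This excludes 2), 4) and 5). In 7), $\tilde q$ is not prime. In 6) with $n=4$, we have $\tilde f+1=(z-a)S^2(z)$ with $S$ entire, and $T_4+1=2T_2^2$. So $\tilde p-a$ is the square of a transcendental entire function, and $\tilde p$ is not prime. In 8), $q_0$ must be linear, and then a) holds.

There remain 1), 3), and 6) with $n=3$. Here $n$ is a prime number, $\tilde g$ is $z^n$ or $T_n$, and the curve $\tilde f(x)=\tilde g(y)$ is irreducible. If $n=2$, then $\tilde q$ is odd, so it is not quadratic and we may assume that the type is 1). The function $\tilde f$ is non-linear because $\tilde p$ is prime, and it lies in $\B$ by Lemma \ref{bt}. If $\tilde f$ is a polynomial, then $\deg\tilde f=\deg\tilde q$. So b) holds provided that $\tilde f$ is prime.

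Suppose that $\tilde f=f_2\circ f_3$ with $f_2,f_3$ non-linear. The curve $f_2(x)=\tilde g(y)$ is irreducible. Let $\Gamma_2$ be its normalization, with coordinate functions $x_2,y_2$. Then $\deg x_2=n$, and
$$f_3\circ\tilde p=x_2\circ v,\qquad\tilde q=y_2\circ v$$
for some $v:\C\to\Gamma_2$.

Suppose that $\Gamma_2=\C$. Then $y_2$ is non-linear, because $f_2\circ x_2=\tilde g\circ y_2$ and $\deg\tilde g=n$. Also $v$ is non-linear, because $\tilde p$ is transcendental or of degree $n$. This contradicts the primality of $\tilde q$. Hence $\Gamma_2=\C^*$ and $v=e^{v_1}$, where $v_1$ is linear since $\tilde q$ is prime.

Let $b$ be the number of branch points of $x_2$. The Riemann--Hurwitz formula gives $b(n-1)=n$ if $\tilde g=z^n$, and $b(n-1)/2=n$ if $\tilde g=T_n$ with $n$ odd. So either $n=b=2$, or $\tilde g=T_3$ and $b=3$.

In the second case, every simple preimage under $f_3$ of one of the three branch points of $x_2$ is a branch point of $x$. There are at most three of those. For transcendental $f_3$ this contradicts Nevanlinna's second main theorem \cite{Ha}. For a polynomial $f_3$ of degree $e$ it gives $3e\le3+2(e-1)$, so that $e=1$, again a contradiction.

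In the first case $\tilde p=z^2$, and $f_3(z^2)=x_2(e^{v_1(z)})$ has the form $\mu(\cos(\alpha z+\beta))$. This function is even, so $\beta\in\pi\Z$. Hence $f_3=\mu\circ(\pm\cos\sqrt{\alpha^2z}\,)$, and a) holds.
\end{proof}

Call two maximal decompositions {\it weakly equivalent} if they are connected by equivalences and by the moves described in Theorem \ref{1.1}. Weakly equivalent decompositions have the same length. Since $\B$ is closed under composition, the next statement says that $\B$ is the transcendental analogue of a Ritt class in the sense of \cite{P1}.

\begin{theorem}\label{first}
Any two maximal decompositions of an entire function are weakly equivalent.
\end{theorem}

\begin{proof}
We first prove the following claim. Let $\D$ be a maximal decomposition of $F$, and let $q\in\B$ be a prime right factor of $F$ that is not quadratic. Then $\D$ is weakly equivalent to a maximal decomposition whose rightmost factor has the form $\mu\circ q$.

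We use induction on the length of $\D$. Write $\D=\D'\circ p$, and let $f$ be the composition of the factors of $\D'$. If $q=\mu\circ p$, there is nothing to prove. Otherwise apply Lemma \ref{move} to $f\circ p=g\circ q$. Alternative a) is impossible: $q$ is not quadratic, and by Lemma \ref{stuck} the function $f$ has no right factor $\cos\sqrt z\circ\mu$. So b) holds, and $\tilde f\in\B$ is a prime right factor of $f$ that is not quadratic. By induction, $\D'$ is weakly equivalent to some $\D''\circ(\mu\circ\tilde f)$. One more move turns $\D''\circ(\mu\circ\tilde f)\circ p$ into $\D''\circ(\mu\circ\tilde g)\circ q$. The claim is proved.

Now let $\D=\D'\circ p$ and $\E=\E'\circ q$ be two maximal decompositions of $F$. We use induction on the sum of their lengths. If one of them has length one, then so does the other, so assume that both are longer.

If $p$ and $q$ are both quadratic, then $q=\mu\circ p$ by Lemmas \ref{stuck} and \ref{move}. Otherwise we may assume that $q$ is not quadratic, and the claim applies. In both cases $\D$ is weakly equivalent to some $\D''\circ q$. Then $\D''$ and $\E'$ are maximal decompositions of the same function, and they are weakly equivalent by induction.
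\end{proof}

This completes the proof of Theorem \ref{1.1}. Each side of each move contains a polynomial or a periodic factor, and this gives the uniqueness statement made in the introduction.

\end{document}
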